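\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{Ramanujan graphs of every degree with large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $d\ge3$ there are infinitely many $d$-regular Ramanujan graphs of logarithmic girth. Such graphs were known when $d-1$ is a prime power. In the bipartite case we reach the Erd\H os--Sachs bound $(1-o(1))\log_{d-1}n$, and we prove the corresponding statement for covers of irregular graphs. The main tool is a probability measure on signings, defined by a truncated determinant, that always satisfies the one-sided Ramanujan bound and is almost uniform on any bounded set of independent cycles. We also obtain non-bipartite Ramanujan graphs of every degree and every large admissible size, with girth at least $(1/3-o(1))\log_{d-1}n$.
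\end{abstract}

\maketitle

\section{Introduction}
A finite $d$-regular graph can imitate the $d$-regular tree in two ways. Its nontrivial eigenvalues can lie in the spectrum of the tree, and its balls of logarithmic radius can be trees. The first property makes short cycles rare \cite{AGV}, but does not exclude them. Benjamini, Fraczyk and Kun \cite{BFK} showed that short cycles can be removed from a sufficiently good expander at some cost in expansion. In particular, Ramanujan graphs of large degree have expanding spanning subgraphs of logarithmic girth. This leads to the extremal question of whether large girth has to cost any expansion at all. Arithmetic constructions \cite{LPS,Ma,Mo} show that it does not when $d-1$ is a prime power. To our knowledge, Ramanujan graphs of logarithmic girth were not known in any other degree. We prove that they exist in all degrees.

\subsection{Main results.}
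Graphs are simple and, except for universal covers, finite. Eigenvalues are those of the adjacency matrix. A connected $d$-regular graph is \emph{Ramanujan} if its eigenvalues other than $\pm d$ have absolute value at most $2\sqrt{d-1}$. The spectrum of a cover of $G$ contains the spectrum of $G$ as a multiset, and the remaining eigenvalues are called \emph{new}.

Let $T$ be the universal cover of a connected graph $G$. We write $\rho$ for the norm of the adjacency operator on $\ell^2(T)$, and $b=\limsup_{r}|B_T(v,r)|^{1/r}$ for the growth rate of $T$. If $G$ is $d$-regular then $\rho=2\sqrt{d-1}$ and $b=d-1$.

\begin{theorem}\label{main}
Let $G$ be a connected graph of minimum degree at least two that is not a cycle. For every $t$ there is a connected cover of $G$ with $n=2^t|V(G)|$ vertices whose new eigenvalues are at most $\rho$ and whose girth is at least
\[(1-o(1))\log_b n\qquad\text{as }t\to\infty .\]
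If $G$ is bipartite then all new eigenvalues lie in $[-\rho,\rho]$.
\end{theorem}

Taking $G=K_{d,d}$ gives the following.

\begin{corollary}\label{regular}
For every $d\ge 3$ there is an infinite family of $d$-regular bipartite Ramanujan graphs of girth at least $(1-o(1))\log_{d-1}n$, where $n$ is the number of vertices.
\end{corollary}

\begin{remark}
A Ramanujan graph has diameter at most $2\log_{d-1}n+O(1)$ \cite{LPS}, so the diameter of these graphs is at most $2+o(1)$ times their girth. Taking $G=K_{c,d}$ with $c\ge2$ and $d\ge3$ gives $(c,d)$-biregular graphs of girth at least $(2-o(1))\log_{(c-1)(d-1)}n$ whose second eigenvalue is at most $\sqrt{c-1}+\sqrt{d-1}$.
\end{remark}

A different argument gives non-bipartite graphs, with a smaller constant.

\begin{theorem}\label{nonbip}
Let $d\ge3$ and $\varepsilon>0$. For every sufficiently large $n$ with $dn$ even there is a non-bipartite $d$-regular Ramanujan graph on $n$ vertices of girth at least $(1/3-\varepsilon)\log_{d-1}n$.
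\end{theorem}

\subsection{Idea of the proof.}
Following Bilu and Linial \cite{BL}, we build a tower of $2$-lifts, each given by a signing of the edges. Marcus, Spielman and Srivastava \cite{MSS} proved that some signing creates no eigenvalue above $\rho$. Their theorem does not say what this signing does to the short cycles. A uniformly random signing halves the density of short cycles, but need not satisfy the exact eigenvalue bound.

To get both properties we weight a signing $s$ by $\det(\rho I-A_s)$ if this matrix is positive definite, and by zero otherwise. An induction on the vertex set bounds the expected diagonal entries of the resolvent from above by their values on the tree. The recursion is the one that Heilmann and Lieb \cite{HL} used for the matching polynomial, and the induction on ratios resembles the proof of the Lov\'asz Local Lemma. Large girth gives an almost equal lower bound for every signing of positive weight. Together the two bounds force the signs at any one vertex to be almost independent of all the other signs.

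Iterating these random lifts, we reach a graph in which each short cycle meets only boundedly many others. A bounded number of further lifts, found by interlacing, removes all the short cycles.

For Theorem \ref{nonbip} we start with a random regular graph and use the edge universality theorem of Huang, McKenzie and Yau \cite{HMY}. We remove the short cycles by switchings, in the manner of \cite{MWW}. Seen from the final graph, the switchings took place at almost uniformly random locations, so undoing them barely changes the Rayleigh quotient of an extremal eigenvector.

\subsection{Motivating examples}
The bipartite graphs of Lubotzky, Phillips and Sarnak \cite{LPS}, Margulis \cite{Ma} and Morgenstern \cite{Mo} have girth about $\frac43\log_{d-1}n$, and we do not improve on them in the degrees where they exist. With no condition on the eigenvalues, Erd\H os and Sachs \cite{ES} obtained girth $(1-o(1))\log_{d-1}n$ in every degree. Linial and Simkin \cite{LS} reached this bound by a random greedy process, and Dahan \cite{Da} exceeded it for large $d$.

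Interlacing gives bipartite Ramanujan graphs of all degrees \cite{MSS} and one-sided Ramanujan covers with any number of sheets \cite{HPS}. A random regular graph is Ramanujan with probability about $0.69$ \cite{HMY}. None of these results provides logarithmic girth. If the bound $2\sqrt{d-1}$ is relaxed to $2\sqrt{d-1}+\varepsilon$, then logarithmic girth in every degree is due to Paredes \cite{Pa}. The use of sparsely distributed short cycles in spectral constructions appears there and in \cite{MOP}.

\section{Signings below the Ramanujan bound}\label{sec-sign}

In this section and the next, $G$, $T$, $\rho$ and $b$ are as in Theorem \ref{main}, and all constants may depend on $G$.

Let $H$ be a cover of $G$. A \emph{signing} is a map $s\colon E(H)\to\{\pm1\}$, and $A_s$ is the signed adjacency matrix. The associated $2$-lift has vertex set $V(H)\times\{\pm1\}$, with $(v,\sigma)$ adjacent to $(w,s_{vw}\sigma)$ for every edge $vw$. Its spectrum is the union of the spectra of $H$ and $A_s$ \cite{BL}. We call $s$ \emph{good} if all eigenvalues of $A_s$ are at most $\rho$. A \emph{good cover of height $k$} is the result of $k$ successive lifts by good signings. Passing to a cover never decreases the girth.

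The sign of a cycle is the product of the signs of its edges. A connected subgraph $F$ is \emph{balanced} if all its cycles are positive. A balanced subgraph has two isomorphic lifts, and an unbalanced one has none. We write $e(F)$ for the number of edges of $F$, and $c(F)=e(F)-|V(F)|+1$ for its \emph{rank}.

\begin{proposition}\label{measure}
For every $\delta>0$ there is $g_1$ with the following property. Every cover $H$ of $G$ of girth at least $g_1$ carries a probability measure on its good signings under which each connected subgraph $F$ is balanced with probability at most $2^{-c(F)}+c(F)\delta$.
\end{proposition}

We begin with the resolvent of the tree. Every finite subtree of $T$ lies in a larger one, so its top eigenvalue is strictly less than $\rho$. For a directed edge $(v,w)$ of $T$, consider the ball of radius $r$ around $w$ in $T-v$, with adjacency matrix $A$. Let $m_r(v,w)$ be the $(w,w)$ entry of $(\rho I-A)^{-1}$. This is a weighted count of closed walks, so it increases with $r$. Taking Schur complements in finite subtrees gives
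\[\frac1{m_{r+1}(v,w)}=\rho-\sum_{u\sim w,\ u\ne v}m_r(w,u),\qquad \sum_{w\sim v}m_r(v,w)<\rho .\]
Hence $m(v,w)=\lim_r m_r(v,w)$ is positive and finite, and
\begin{equation}\label{rec}
\frac1{m(v,w)}=\rho-\sum_{u\sim w,\ u\ne v}m(w,u),\qquad
\kappa(v):=\rho-\sum_{w\sim v}m(v,w)\ge0 .
\end{equation}
These numbers are invariant under deck transformations, so they are defined on $G$ and on all its covers. In the $d$-regular case $m=1/\sqrt{d-1}$ and $\kappa=(d-2)/\sqrt{d-1}$.

\begin{lemma}\label{kappa}
We have $\kappa(v)>0$ for every $v$. Moreover, $\rho$ is less than the top eigenvalue $\lambda_1$ of $G$.
\end{lemma}

\begin{proof}
Let $\phi>0$ be the top eigenvector of $G$, and lift it to $T$. For a finitely supported real function $f$ on $T$,
\[\langle(\lambda_1I-A_T)\phi f,\phi f\rangle=\sum_{vw\in E(T)}\phi(v)\phi(w)(f(v)-f(w))^2 .\]
The tree $T$ is a bounded subdivision of a tree of minimum degree at least three, so its Cheeger constant is positive. By the Cheeger inequality \cite{Do}, the right side is at least a fixed positive multiple of $\|\phi f\|^2$. Thus $\rho<\lambda_1$.

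For an edge $vw$, equation \eqref{rec} gives $\kappa(w)=1/m(v,w)-m(w,v)$. So each of $\kappa(v)=0$ and $\kappa(w)=0$ is equivalent to $m(v,w)m(w,v)=1$. If $\kappa$ vanishes somewhere, it therefore vanishes everywhere, and then
\begin{align*}
\rho\sum_{v\in V(G)}\phi(v)^2&=\sum_{vw\in E(G)}\big(m(v,w)\phi(v)^2+m(w,v)\phi(w)^2\big)\\
&\ge2\sum_{vw\in E(G)}\phi(v)\phi(w)=\lambda_1\sum_{v\in V(G)}\phi(v)^2 .
\end{align*}
This contradicts $\rho<\lambda_1$.
\end{proof}

Fix a cover $H$ of $G$, with vertex set $V$. For $U\subseteq V$ let $M_U$ be the principal submatrix of $\rho I-A_s$ indexed by $U$. Define
\[W_U(s)=\begin{cases}\det M_U&\text{if $M_U$ is positive definite,}\\0&\text{otherwise,}\end{cases}\]
with $W_\emptyset=1$. Let $Z_U$ be the average of $W_U$ over all signings of $H$. If $Z_U>0$, let $\mu_U$ be the probability measure with density $W_U/Z_U$ with respect to the uniform measure. Under $\mu_U$ the signs of the edges not contained in $U$ are uniform and independent of everything else.

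\begin{lemma}\label{ratio}
For every $U\subseteq V$ we have $Z_U>0$, and for every $v\in U$,
\[\frac{Z_U}{Z_{U\setminus v}}\ \ge\ \rho-\sum_{w\in U,\ w\sim v}m(v,w).\]
\end{lemma}

\begin{proof}
We use induction on $|U|$, starting from $Z_\emptyset=1$. Put $U'=U\setminus v$. When $M_{U'}$ is positive definite, let $R=M_{U'}^{-1}$ and
\[Q=\sum_{w,w'}s_{vw}s_{vw'}R_{ww'},\]
where $w$ and $w'$ run over the neighbours of $v$ in $U'$. The Schur complement of $M_{U'}$ in $M_U$ is $\rho-Q$. Therefore
\begin{equation}\label{schur}
W_U=W_{U'}\cdot\max(\rho-Q,0).
\end{equation}
When $M_{U'}$ is not positive definite, both weights vanish.

Let $w\in U'$ be a neighbour of $v$. If $M_{U'}$ is positive definite, then so is $M_{U'\setminus w}$, and $W_{U'}R_{ww}=W_{U'\setminus w}$ by Cramer's rule. For all other signings $W_{U'\setminus w}\ge0$. Using the induction hypothesis and $v\notin U'$, we get
\[\E_{\mu_{U'}}R_{ww}\le\frac{Z_{U'\setminus w}}{Z_{U'}}\le\Big(\rho-\sum_{u\sim w,\ u\ne v}m(w,u)\Big)^{-1}=m(v,w).\]
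Under $\mu_{U'}$ the signs at $v$ are uniform and independent of $R$, so the terms of $Q$ with $w\ne w'$ have mean zero. By \eqref{schur},
\[\frac{Z_U}{Z_{U'}}\ge\rho-\E_{\mu_{U'}}Q\ge\rho-\sum_{w\in U,\ w\sim v}m(v,w)\ge\kappa(v)>0.\qedhere\]
\end{proof}

The inequality $Z_V>0$ says that a good signing exists, which recovers the theorem of \cite{MSS}. We need more information about the measure.

\begin{proof}[Proof of Proposition \ref{measure}]
By Lemma \ref{kappa} we can choose $r$ such that
\[\sum_{w\sim v}\big(m(v,w)-m_r(v,w)\big)\le\delta\kappa(v)\qquad\text{for every }v .\]
Put $g_1=2r+4$. We show that $\mu_V$, which is supported on good signings, has the required property.

Fix $v\in V$, and use the notation of the last proof with $U=V$. The ball of radius $r+1$ around $v$ induces a tree. Let $B$ be its vertex set with $v$ removed. Whenever $M_{V\setminus v}$ is positive definite, the Schur complement formula shows that the principal submatrix of $R$ on $B$ is at least $M_B^{-1}$ in the positive semidefinite order. The matrix $M_B$ is block diagonal, with one block for each neighbour $w$ of $v$. Signs on a tree can be removed by conjugating with a diagonal $\pm1$ matrix, so $(M_B^{-1})_{ww}=m_r(v,w)$. Hence $Q\ge\sum_{w\sim v}m_r(v,w)$, and so $\rho-Q\le(1+\delta)\kappa(v)$. Since $Z_V/Z_{V\setminus v}\ge\kappa(v)$, equation \eqref{schur} gives the pointwise bound
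\[\mu_V\le(1+\delta)\,\mu_{V\setminus v}.\]

Thus $\mu_V$ is within total variation distance $\delta$ of a measure that is invariant under flipping the sign of any edge at $v$. As $v$ was arbitrary, flipping any one edge moves $\mu_V$ by at most $2\delta$. Replacing the sign of that edge by a fresh uniform sign therefore moves $\mu_V$ by at most $\delta$.

Make this replacement on each of the $c(F)$ edges of $F$ outside a spanning tree. Markov operators contract total variation, so the measure moves by at most $c(F)\delta$. Afterwards $F$ is balanced with probability exactly $2^{-c(F)}$.
\end{proof}

Random signings will make short cycles rare. To remove the remaining ones we prescribe their signs.

\begin{lemma}\label{negative}
For every family of vertex-disjoint cycles in a cover $H$ of $G$, there is a good signing in which all these cycles are negative.
\end{lemma}

\begin{proof}
We use two results from \cite{MSS}. First, the polynomials $\det(zI-A_s)$ form an interlacing family, for any ordering of the edges. Consequently, if some signs are fixed, the average $f$ of these polynomials over the other signs is real-rooted, and for some choice of the other signs the top eigenvalue of $A_s$ is at most the largest root of $f$. Second, the roots of the matching polynomial $\mathcal M_X$ of a graph $X$ are real and are bounded by the spectral radius of its universal cover. So $\mathcal M_X(z)>0$ for every $z>\rho$ and every subgraph $X$ of $H$.

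Fix the signs on the given cycles so that each cycle is negative. Grouping the permutations in the determinant by their cycles of length at least three gives
\[\det(zI-A_s)=\sum_{\mathcal C}\mathcal M_{H-V(\mathcal C)}(z)\prod_{C\in\mathcal C}\big(-2s(C)\big),\]
where $\mathcal C$ runs over all families of vertex-disjoint cycles, including the empty one, and $s(C)$ is the sign of $C$. Averaging kills every term in which $\mathcal C$ uses an edge whose sign was not fixed. Only the subfamilies of the given family remain, and each contributes $2^{|\mathcal C|}\mathcal M_{H-V(\mathcal C)}(z)$. Hence $f(z)>0$ for all $z>\rho$, and the first result gives a good signing.
\end{proof}

A \emph{tour} is a nonempty closed walk that never backtracks, not even at its base point. Covering maps send tours to tours. In a graph of girth at least $g$, every tour of length less than $2g$ is a cycle, because a repeated vertex would split it into two parts that each contain a cycle.

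\begin{lemma}\label{double}
Let $H$ be a cover of $G$ of girth at least $g$, and let $L<2g$. Suppose that every cycle of length at most $L$ meets at most $D$ such cycles, itself included. Then $H$ has a good cover of height $D$ and girth greater than $L$.
\end{lemma}

\begin{proof}
Colour these cycles with $D$ colours so that cycles of the same colour are vertex-disjoint. We perform $D$ lifts. Before the $i$-th lift, consider the cycles of the current cover that project isomorphically onto a cycle of colour $i$. They are vertex-disjoint, so Lemma \ref{negative} lets us make all of them negative.

Suppose that the final cover has a cycle of length at most $L$. It projects to a tour in $H$, which must be a cycle, say of colour $i$. Its images at all intermediate levels are then cycles of the same length. But the image just before the $i$-th lift was negative and has no isomorphic lift, a contradiction.
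\end{proof}

Applying this lemma repeatedly shows that $G$ has good covers of arbitrarily large girth, though with no useful bound on their size.

\section{The proof of Theorem \ref{main}}

We first record two facts about graphs whose size is comparable to their girth.

\begin{lemma}\label{small}
There are functions $K_0(a)$ and $D_0(a,K)$ such that the following holds for every $a\ge1$ and every connected graph $F$ of girth at least $g\ge5$.
\begin{enumerate}
\item If $e(F)\le ag$, then $c(F)\le K_0(a)$.
\item If $c(F)\le K$, then at most $D_0(a,K)$ non-backtracking walks of length at most $ag$ start and end at any given vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $r=\lfloor g/8\rfloor$, and let $S$ be a maximal set of vertices at mutual distances greater than $r$. If $|S|\ge2$, the balls of radius $\lfloor r/2\rfloor$ around its points are disjoint and have more than $g/16$ vertices each. So $|S|\le32a$. Take a spanning forest consisting of trees of depth at most $r$ rooted at the points of $S$. Since $4r+2<g$, no further edge has both ends in one tree, and any two trees are joined by at most one edge. Hence $c(F)\le|S|^2$.

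(2) Such a walk is determined by the sequence of directed edges that it uses outside a fixed spanning tree. There are at most $2K$ of these directed edges. Two uses of the same directed edge are at least $g$ steps apart, so the sequence has length at most $2K(a+1)$.
\end{proof}

The next proposition multiplies the girth by any fixed factor at a controlled cost.

\begin{proposition}\label{step}
Let $\beta>\log_2b$, $0<\varepsilon\le1$ and $a\ge1$. There are $g_0$ and $A$ with the following property. Let $H$ be a cover of $G$ with $n$ vertices and girth at least $g\ge g_0$, and let $L$ be an integer with $g\le L\le ag$. Then $H$ has a good cover of girth greater than $L$ and height at most
\[(1+\varepsilon)\beta L+\varepsilon\log_2n+A .\]
\end{proposition}

\begin{proof}
Call a tour \emph{short} if its length is at most $L$. A \emph{flower with $p$ petals} is the union of a short tour $\gamma$ and of short tours $\gamma_1,\dots,\gamma_p$ that meet $\gamma$ and have pairwise distinct edge sets. We allow $\gamma$ to be one of the $\gamma_j$. A flower is connected and has minimum degree at least two, and the same holds for its image under a covering map.

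\medskip
\noindent{\bf Claim 1:} Let $H''\to H'\to H$ be coverings, and let $F\subseteq H'$ be the image of a flower with $p$ petals in $H''$. Then $e(F)\le Lc(F)$. If $c(F)\le K$, then $p\le D_0(3a,K)$.

\medskip
\noindent{\bf Proof of Claim 1:} Build $F$ by adding the images of $\gamma,\gamma_1,\dots,\gamma_p$ in turn. The first has rank at least one. A later tour that contributes a new edge increases the rank, since otherwise it would only attach trees and so create a leaf. Each tour contributes at most $L$ edges. This proves the first assertion.

For each $j$, walk along $\gamma$ from its base point to $\gamma_j$, go around $\gamma_j$, return the same way, and erase all backtracking. The resulting closed walk has length at most $3L$, and its cyclic reduction is a rotation of $\gamma_j$. So these $p$ walks are distinct. By unique path lifting their images in $F$ are distinct too, and Lemma \ref{small}(2) proves the second assertion.

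\medskip
We now choose the constants
\[K=\lceil8/\varepsilon^2\rceil,\qquad D=D_0(3a,K),\qquad K'=K_0((D+2)a),\qquad\delta=2^{-K'}/K' .\]
Take $g_0\ge5$ large enough for Proposition \ref{measure} to apply with this $\delta$, and put
\[k=\lceil(1+\varepsilon)\beta L+\varepsilon\log_2n\rceil .\]
Construct a random tower $H=H_0,H_1,\dots,H_k$ by signing each $H_i$ according to the measure of Proposition \ref{measure}. Below, implied constants depend only on $G,\beta,\varepsilon$ and $a$.

\medskip
\noindent{\bf Claim 2:} If $g_0$ is large enough, then with positive probability $H_k$ has no flower with $D+1$ petals.

\medskip
\noindent{\bf Proof of Claim 2:} A \emph{lineage} is a sequence of connected subgraphs $F_i\subseteq H_i$, $0\le i\le k$, each of minimum degree at least two, such that $F_{i+1}$ projects onto $F_i$ and
\[e(F_i)\le(D+2)L,\qquad c(F_i)\ge c_*:=\max\{K,\,e(F_0)/L\}\qquad\text{for all }i.\]
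By Claim 1, the images of a flower with $D+1$ petals form a lineage. So it is enough to show that the expected number of lineages is less than one. By Lemma \ref{small}(1), every lineage has $c_*\le c(F_i)\le K'$.

Call step $i$ of a lineage \emph{rigid} if $F_{i+1}\to F_i$ is an isomorphism. At a non-rigid step, the vertices and edges of $F_i$ that have two preimages in $F_{i+1}$ form a nonempty subgraph $\Phi$, and
\[e(F_{i+1})=e(F_i)+e(\Phi),\qquad c(F_{i+1})=c(F_i)+e(\Phi)-|V(\Phi)| .\]
If $\Phi$ contains a cycle, the number of edges grows by at least $g$. This happens at most $(D+2)a$ times. If $\Phi$ is a forest, the rank decreases. This can happen at most $K'$ times without an intervening step of the first kind. Hence every lineage has at most $J$ non-rigid steps, where $J=O(1)$.

Each $F_i$ is the edge-disjoint union of at most $3K'$ paths, possibly closed, whose interior vertices have degree two. Since $F_{i+1}$ has minimum degree at least two, it is a union of lifts of these paths. So, given $F_i$ and $H_{i+1}$, there are at most $2^{6K'}$ choices for $F_{i+1}$. A rigid step requires $F_i$ to be balanced, and then there are two choices. Given $H_0,\dots,H_i$, the expected number of rigid continuations of $F_i$ is therefore at most
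\[2\big(2^{-c(F_i)}+c(F_i)\delta\big)\le2^{2-c_*}.\]
Summing over the positions of the non-rigid steps, we find that the expected number of lineages starting from a given $F_0$ is at most
\[(k+1)^J\,2^{7K'J}\,2^{(2-c_*)k}.\]

Since $\beta>\log_2b$, each vertex of $H$ starts $O(2^{\beta\ell})$ non-backtracking walks of length $\ell$. Order the paths of $F_0$ so that each one after the first starts on an earlier one. This shows that there are at most $nL^{O(1)}2^{\beta e}$ choices of $F_0$ with $e$ edges. We have $L=O(k)$ and $e\le c_*L$. Thus the expected number of lineages with $e(F_0)=e$ is at most $k^{O(1)}2^{x}$, where
\[x=\log_2n+2k-c_*(k-\beta L).\]
Our choice of $k$ gives $\log_2n\le k/\varepsilon$ and $k-\beta L\ge\varepsilon k/2$. As $c_*\ge8/\varepsilon^2$, we get $x\le(2-3/\varepsilon)k\le-k$. There are $O(k)$ values of $e$, so the expected number of lineages is at most $k^{O(1)}2^{-k}$. Since $k\ge\beta g_0$, the claim follows.

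\medskip
Fix a tower as in Claim 2. For every short tour $\gamma$ in $H_k$, the union of all short tours meeting $\gamma$ has at most $DL$ edges, and hence rank at most $K'$. A flower in any cover of $H_k$ projects into such a union. By Claim 1 it has at most $D'=D_0(3a,K')$ petals. In particular, in every cover of $H_k$, each short cycle meets at most $D'$ short cycles.

By Lemma \ref{double}, any such cover has a good cover of height $D'$ whose girth is at least twice as large or exceeds $L$. After $\lceil\log_2a\rceil+1$ rounds the girth exceeds $L$. So we may take $A=1+D'(\lceil\log_2a\rceil+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\beta>\log_2b$. We first obtain logarithmic girth with some constant. Take $g_0$ and $A$ from Proposition \ref{step} with $\varepsilon=1$ and $a=4$. By Lemma \ref{double}, $G$ has a good cover of girth at least $g_0$. Applying the proposition repeatedly, we get good covers of girth at least $4^jg_0$ whose sizes $n_j$ satisfy
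\[\log_2n_{j+1}\le2\log_2n_j+2\beta\,4^{j+1}g_0+A .\]
Hence $\log_2n_j=O(4^j)$. So there is a constant $B$ such that, for every $g\ge1$, some good cover of $G$ has girth at least $g$ and at most $2^{Bg}$ vertices.

Now let $\varepsilon>0$ be small and let $L$ be large. Apply Proposition \ref{step} to such a cover, with $g=\lceil\varepsilon L\rceil$ and $a=1/\varepsilon$. We get a good cover of $G$ of girth greater than $L$ whose size $n'$ satisfies
\[\log_2n'\le(1+\varepsilon)(\beta+\varepsilon B)L+O_{\beta,\varepsilon}(1).\]
We are free to choose first $\beta$ and then $\varepsilon$. So for every $\beta'>\log_2b$ and every large $L$, there is a good cover of girth greater than $L$ and height at most $\beta'L$.

Given a large $t$, take $L=\lfloor t/\beta'\rfloor$ and add good lifts until the height is exactly $t$. Since $\beta'$ can be arbitrarily close to $\log_2b$, this gives the bound on the girth. The new eigenvalues are at most $\rho<\lambda_1$, so the cover is connected. If $G$ is bipartite, they are symmetric about zero.
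\end{proof}

\section{The proof of Theorem \ref{nonbip}}

For a $d$-regular graph $X$ with eigenvalues $d=\lambda_1\ge\dots\ge\lambda_n$, put $\lambda(X)=\max(\lambda_2,-\lambda_n)$. In this section $G$ is a uniformly random $d$-regular graph on $n$ labelled vertices.

\begin{theorem}[\cite{HMY}]\label{edge}
For every $d\ge3$ there is $C_d>0$ such that each of
\[C_dn^{2/3}\big(\lambda_2(G)-2\sqrt{d-1}\big)\quad\text{and}\quad C_dn^{2/3}\big(-\lambda_n(G)-2\sqrt{d-1}\big)\]
converges in distribution to the Tracy--Widom law of the Gaussian orthogonal ensemble.
\end{theorem}

This law has no atoms and gives mass greater than $0.83$ to $(-\infty,0)$. We may assume that $\varepsilon<1/3$. By a union bound, for large $n$,
\begin{equation}\label{margin}
\mathbb P\big(\lambda(G)\le2\sqrt{d-1}-n^{-2/3-\varepsilon/2}\big)\ge0.66 .
\end{equation}

Put $L=\lfloor(1/3-\varepsilon)\log_{d-1}n\rfloor$ and $\Lambda=(d-1)^L\le n^{1/3-\varepsilon}$. As before, a cycle is short if its length is at most $L$. The usual first moment computations in the configuration model \cite{Bo} give two bounds for $\ell\le3L$. The expected number of cycles of length $\ell$ is $O((d-1)^\ell/\ell)$. The expected number of connected subgraphs with $\ell$ edges, rank two and minimum degree at least two is $O(\ell^3(d-1)^\ell/n)$. Hence, with probability $1-o(1)$:
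\begin{enumerate}
\item[(i)] the number $k$ of short cycles is at most $\Lambda\log n$;
\item[(ii)] at most $\Lambda^2\log n$ edges lie on cycles of length at most $2L+1$;
\item[(iii)] no connected subgraph with at most $3L$ edges has rank two or more.
\end{enumerate}

List the short cycles $C_1,\dots,C_k$ in a uniformly random order, and let $\ell_i$ be the length of $C_i$. For each $i$, independently choose a uniform directed edge $x_iy_i$ of $C_i$ and a uniform directed edge $x_i'y_i'$ of $G$. Their endpoints are called \emph{ends}. Let $I_i$ be the path $C_i-x_iy_i$, and let $G^\circ$ be $G$ with all the chosen edges deleted. Call the outcome \emph{valid} if
\begin{itemize}
\item[(V)] the $4k$ ends are distinct, $G^\circ$ has no short cycle, and the paths of length at most $L$ in $G^\circ$ that join two distinct ends are exactly $I_1,\dots,I_k$.
\end{itemize}
For a valid outcome, let $G'$ be obtained from $G^\circ$ by adding the edges $x_ix_i'$ and $y_iy_i'$. It is simple and $d$-regular. A short cycle in $G'$ would use a new edge, and would continue from its primed end along a path of $G^\circ$ to another end. This contradicts (V), so $G'$ has girth greater than $L$.

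Call a valid outcome \emph{tame} if $k\le\Lambda\log n$ and at most $n^{2/3}$ edges of $G'$ lie on cycles of length at most $2L+1$. Tameness depends only on $G'$ and $k$.

\medskip
\noindent{\bf Claim 3:} The outcome is valid and tame with probability $1-o(1)$.

\medskip
\noindent{\bf Proof of Claim 3:} Assume (i)--(iii). By (iii), the short cycles are at mutual distances greater than $L$, and $I_i$ is the only path of length at most $L$ from $x_i$ to $y_i$ in $G-x_iy_i$. So the outcome is valid unless some edge $x_i'y_i'$ lies within distance $L$ of a short cycle or of another edge $x_j'y_j'$, or lies on a cycle of length at most $L+1$. The probability of this is $O((k^2L\Lambda+k\Lambda^2\log n)/n)=o(1)$.

A cycle of length at most $2L+1$ in $G'$ either is a cycle of $G$ or stays within distance $L$ of an end. Such cycles therefore cover at most $\Lambda^2\log n+O(k\Lambda)\le n^{2/3}$ edges. This proves the claim.

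\medskip
\noindent{\bf Claim 4:} Condition on the outcome being valid and tame, and on $G'$ and $(\ell_1,\dots,\ell_k)$. Then each end equals any given vertex with probability at most $2/n$.

\medskip
\noindent{\bf Proof of Claim 4:} Let $P_i$ be the directed path in $G'$ that goes from $x_i'$ to $x_i$, along $I_i$ to $y_i$, and then to $y_i'$. It has $\ell_i+1$ edges, and $(G',P_1,\dots,P_k)$ determines the outcome.

Conversely, take any directed paths of these lengths in $G'$, and delete the first and last edge of each. Suppose that (V) holds for the resulting graph, with $I_i$ the remainder of the $i$-th path. Adding the edges $x_iy_i$ and $x_i'y_i'$ then gives a simple $d$-regular graph whose short cycles are exactly the $I_i+x_iy_i$. So these paths come from a valid outcome.

Every valid outcome with these lengths has the same probability, namely $(Nk!)^{-1}\prod_i(2\ell_i\,dn)^{-1}$, where $N$ is the number of $d$-regular graphs on the vertex set. If we also condition on all $P_j$ with $j\ne i$, then $P_i$ is therefore uniform among the paths for which (V) holds.

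Let $P$ be a non-backtracking walk with $\ell_i+1$ edges in $G'$. Suppose that no edge of $P$ lies on a cycle of length at most $2L+1$, and that $P$ stays at distance greater than $L$ from the other $P_j$. Then $P$ is a path, and (V) still holds when $P_i$ is replaced by $P$. Indeed, restoring the two end edges of the old $P_i$ creates no path of length at most $L$ between the other ends, because those ends were at distance greater than $L$ from these edges in $G^\circ$. The ends on $P$ are too far from the other ends to be joined to them by such a path. An additional path of length at most $L$ between two ends on $P$ would put an edge of $P$ on a cycle of length at most $2L+1$.

Each vertex and each edge of a uniformly random non-backtracking walk in a regular graph is uniformly distributed. So the proportion of walks $P$ that we have excluded is $O(L(n^{2/3}+kL\Lambda)/n)=o(1)$. Thus $P_i$ is uniform on a set that contains at least half of all non-backtracking walks of its length. The claim follows.

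\begin{proof}[Proof of Theorem \ref{nonbip}]
Choose a unit vector $\psi$, depending only on $G'$, that is orthogonal to the constants and satisfies $|\langle A_{G'}\psi,\psi\rangle|=\lambda(G')$. The symmetric matrix $A_G-A_{G'}$ has two entries $\pm1$ in the row of each end, and no other nonzero entries. Since $G$ is also $d$-regular,
\[\lambda(G')-\lambda(G)\le|\langle(A_G-A_{G'})\psi,\psi\rangle|\le2\sum_{v\text{ an end}}\psi(v)^2 .\]
By Claim 4, the conditional expectation of the right side is at most
\[16k/n\le16n^{-2/3-\varepsilon}\log n .\]
By Markov's inequality and Claim 3, with probability $1-o(1)$ the graph $G'$ has girth greater than $L$ and satisfies $\lambda(G')\le\lambda(G)+n^{-2/3-\varepsilon/2}$. Together with \eqref{margin}, this gives $\lambda(G')\le2\sqrt{d-1}$ with probability at least $0.66-o(1)$. Since $2\sqrt{d-1}<d$, such a graph is connected and is not bipartite.
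\end{proof}

\begin{remark}
For fixed $d$, this proof is a randomized polynomial time algorithm, and its output can be checked in polynomial time. The proof of Theorem \ref{main} does not give an efficient algorithm. We do not know how to sample from $\mu_V$, or how to find the signing of Lemma \ref{negative}, in polynomial time.
\end{remark}

\section{Future directions}

We expect that the constant $1/3$ in Theorem \ref{nonbip} can be replaced by $1$. Our argument stops at $1/3$ because it pays about $1/n$ for each short cycle, while the available margin is about $n^{-2/3}$.

It would be useful to have a deterministic polynomial time construction of the graphs in Corollary \ref{regular}. It is also natural to ask whether the arithmetic constant $4/3$ can be reached in every degree.

Finally, we return to the setting of \cite{BFK}. Fix $d\ge3$, and let $X$ be a large regular graph of even order whose nontrivial eigenvalues are at most a sufficiently small fraction of its degree in absolute value. Must $X$ contain a spanning $d$-regular Ramanujan subgraph of logarithmic girth?

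\end{document}
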